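\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\Mmax}{\mathcal M_{\max}}
\newcommand{\dM}{d_{\mathcal M}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\hh}{\mathfrak h}
\newcommand{\vep}{\varepsilon}
\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Leb}{Leb}

\title[A prime orbit theorem without exponent thresholds]
{A prime orbit theorem for surface diffeomorphisms without exponent thresholds}
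\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a prime orbit theorem that puts no condition on Lyapunov exponents. Let $f$ be a $C^\infty$ diffeomorphism of a closed surface with topological entropy $h>0$. There is $\delta>0$ such that, for every $K>0$,
\[
\sharp\bigl\{x\in\Fix(f^n):|\det(I-D_xf^n)|\gs e^{-Kn}\bigr\}
=e^{nh}\sum_{l_i\mid n}l_i+O(e^{n(h-\delta)}),
\]
where the $l_i$ are the periods of the homoclinic classes of entropy $h$. For Gevrey diffeomorphisms, which include the analytic ones, $e^{-Kn}$ can be replaced by $\exp(-e^{o(n)})$. Both ranges are optimal. For almost every analytic or Gevrey diffeomorphism, the formula counts all fixed points of $f^n$. In every dimension, the corresponding growth rates are at most the entropy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A prime orbit theorem expresses the asymptotic number of periodic orbits of a chaotic system through its topological entropy. The model results are those of Huber \cite{Huber} and Margulis \cite{Margulis} for closed geodesics in negative curvature, and of Parry and Pollicott \cite{PP} for Axiom A flows. For a basic set of a diffeomorphism, with entropy $h>0$ and period $l$, Markov partitions \cite{Bowen70} show that there are about $le^{nh}$ points of period $n$ when $l\mid n$.

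For general surface diffeomorphisms, the theory has been built for \emph{$\chi$-hyperbolic} periodic points, those with no Lyapunov exponent in $[-\chi,\chi]$. Lower bounds of increasing precision are due to Katok \cite{Katok}, Sarig \cite{Sarig} and Buzzi \cite{Buzzi20}. In class $C^\infty$, Burguet \cite{Burguet} showed that $\chi$-hyperbolic saddles grow at most at the rate of the entropy. Using the work of Buzzi, Crovisier and Sarig \cite{BCS,SPR}, Liao and Tong \cite{LT1} found the exact asymptotic on each homoclinic class of entropy $h>0$, for a suitable threshold on the negative exponent. They also report an independent growth estimate by Buzzi, Crovisier and Sarig, which we have not seen. In \cite{LT2}, Liao and Tong allowed every $\chi\in(0,h)$, included $\chi$-hyperbolic sinks and sources, and obtained a global formula with an exponential remainder. None of these upper bounds covers elliptic points, or orbits whose exponents tend to zero.

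Much less is known about the set of all periodic points. Artin and Mazur \cite{AM} proved that isolated periodic points grow at most exponentially for a dense set of maps. Kaloshin \cite{Kaloshin} showed that arbitrarily fast growth is locally generic. It also occurs for analytic maps \cite{Asaoka} and throughout generic families \cite{Berger}. Arnold \cite{Arnold} asked whether the growth is nevertheless at most exponential with probability one. The best general bound we know is the estimate $\exp(Cn^{1+\vep})$ of Kaloshin and Hunt \cite{KH01,KH07}.

In this paper we drop the condition on the exponents. We count all periodic points except the extremely degenerate ones, and we determine exactly how much degeneracy can be allowed. For almost every analytic diffeomorphism, no exception is needed.

We regard a closed manifold $M$ as a submanifold of the unit ball of $\R^N$. A map is \emph{Gevrey} if $\|D^jf\|\ls B^{j+1}(j!)^s$ in local charts, for some $B,s\gs1$ and all $j$. The case $s=1$ is that of real-analytic maps. Whenever Gevrey maps are discussed, $M$ is a real-analytic submanifold. For $x\in\Fix(f^n)$ put
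\[
\Delta_n(x)=|\det(I-D_xf^n)|.
\]
Given $X\subset M$ and a sequence $\gamma=(\gamma_n)$ in $(0,1]$, define
\[
\Fix_\gamma(f,X,n)=\{x\in X\cap\Fix(f^n):\Delta_n(x)\gs\gamma_n\},
\]
and let $P_\gamma(f,X,n)$ be the subset of points of least period $n$. We call $\gamma$ \emph{admissible} for $f$ if
\[
\log(1/\gamma_n)=O(n),
\qquad\text{or}\qquad
f\text{ is Gevrey and }\log(1/\gamma_n)\ls e^{o(n)}.
\]
For large $n$, the condition $\Delta_n\gs\gamma_n$ holds at every $\chi$-hyperbolic saddle. With $\gamma_n=e^{-Kn}$ it also admits sinks, sources, elliptic points, and saddles whose exponents are exponentially small in $n$.

Instead of discarding degenerate points, one may merge those that are hard to tell apart. A \emph{$\tau$-cluster} of $f^n$ is a nonempty intersection of $\Fix(f^n)$ with a connected component of $\{x\in M:|f^nx-x|\ls\tau\}$.

Recall that the homoclinic class $\HH$ of a saddle orbit is the closure of the union of the saddle orbits homoclinically related to it. Its period $l(\HH)$ is the greatest common divisor of their periods. A $C^\infty$ surface diffeomorphism with positive entropy has finitely many ergodic measures of maximal entropy, and their supports are homoclinic classes \cite{BCS}. We write $l_1,\dots,l_\kappa$ for the periods of these classes, and put
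\[
c_f(n)=\sum_{i:\ l_i\mid n}l_i .
\]

\begin{theorem}\label{main}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface $M$ with $h=\htop(f)>0$. There are $\delta,K_0>0$ such that the following holds for every admissible sequence $\gamma$.
\begin{enumerate}
\item For every homoclinic class $\HH$ of positive entropy,
\[
\lim_{\substack{l(\HH)\mid n\\ n\to\infty}}
\frac{\sharp P_\gamma(f,\HH,n)}{e^{n\htop(f,\HH)}}=l(\HH).
\]
\item Both $\sharp\Fix_\gamma(f,M,n)$ and $\sharp P_\gamma(f,M,n)$ equal
$c_f(n)e^{nh}+O(e^{n(h-\delta)})$.
\item If $\gamma_n\ls e^{-K_0n}$, the number of $\gamma_n$-clusters of $f^n$ is also
$c_f(n)e^{nh}+O(e^{n(h-\delta)})$.
\end{enumerate}
\end{theorem}

The main term comes from the count of $\chi$-hyperbolic points in \cite{LT1,LT2}, which we quote. What is new is that all the other points are exponentially negligible. Admissibility is also necessary, in both regularity classes.

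\begin{theorem}\label{sharp}
Let $M$ be a closed surface and $\gamma$ a sequence in $(0,1]$. If the condition $\log(1/\gamma_n)=O(n)$ fails, there is a $C^\infty$ diffeomorphism $f$ of $M$ with
\[
0<\htop(f)<\limsup_{n\to\infty}\frac1n\log\sharp P_\gamma(f,M,n).
\]
If the condition $\log(1/\gamma_n)\ls e^{o(n)}$ fails, then $f$ can be chosen Gevrey.
\end{theorem}

One part of the argument works in all dimensions. Put $d_n(x,y)=\max_{0\ls k\ls n}|f^kx-f^ky|$.

\begin{theorem}\label{anydim}
Let $f$ be a $C^\infty$ self-map of a closed manifold $M$, and let $\gamma$ be admissible. For every $\eta>0$ there is $\vep>0$ such that, for all large $n$, every set of $d_n$-diameter at most $\vep$ contains at most $e^{\eta n}$ points of $\Fix_\gamma(f,M,n)$. Consequently,
\[
\limsup_{n\to\infty}\frac1n\log\sharp\Fix_\gamma(f,M,n)\ls\htop(f).
\]
\end{theorem}

For large $n$, all $\chi$-hyperbolic points have $\Delta_n\gs1/2$. So Theorem \ref{anydim} answers Burguet's question \cite[Question 3.1]{Burguet} of whether his periodic expansiveness theorem holds in dimension three and higher.

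We now turn to all periodic points. As in \cite{KH01,KH07}, ``almost every'' refers to a random analytic perturbation of an arbitrary given map. Let $\Pi$ be the nearest-point retraction of a tubular neighborhood onto $M$. For a diffeomorphism $f$ and $\theta>0$, put
\begin{equation}\label{family}
f_\xi=\Pi\circ(f+\xi),\qquad
\xi(y)=\sum_{\alpha\in\Z_{\gs0}^N}\theta^{1+|\alpha|}\,\xi_\alpha\,y^\alpha,
\end{equation}
where the $\xi_\alpha$ are independent and uniformly distributed in $[-1,1]^N$. As $\theta\to0$, the maps $f_\xi$ tend to $f$ in $C^\infty$, uniformly in $\xi$. In particular, they are diffeomorphisms for small $\theta$. They are analytic, or Gevrey, if $f$ is.

\begin{theorem}\label{ae}
Let $f$ be a Gevrey diffeomorphism of a closed manifold $M$, and let $\theta>0$ be sufficiently small. For almost every $\xi$, the map $g=f_\xi$ satisfies
\[
\limsup_{n\to\infty}\frac1n\log\sharp\Fix(g^n)\ls\htop(g).
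\]
If moreover $M$ is a surface and $h=\htop(g)>0$, then for some $\delta>0$,
\begin{equation}\label{full}
\sharp\Fix(g^n)=c_g(n)e^{nh}+O(e^{n(h-\delta)}).
\end{equation}
\end{theorem}

The first assertion answers Arnold's question, in this formulation, for analytic and Gevrey diffeomorphisms. The second is a prime orbit theorem with no restriction on the orbits.

\begin{corollary}\label{zeta}
Formula \eqref{full} holds on a dense subset of the $C^\infty$ diffeomorphisms of positive entropy of any closed surface. Whenever it holds, the Artin--Mazur zeta function $\exp\sum_n\sharp\Fix(g^n)z^n/n$ extends meromorphically to $|z|<e^{-h+\delta}$.
\end{corollary}

\begin{remark}
We do not know whether Theorem \ref{ae} holds for every $C^\infty$ diffeomorphism $f$. By Theorems \ref{main} and \ref{anydim}, it would follow from an almost sure bound $\Delta_n\gs e^{-Kn}$ on $\Fix(f_\xi^n)$, with any $K=K(\xi)$.
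\end{remark}

\medskip
\noindent{\bf Strategy of proof}
\medskip

\begin{enumerate}
\item \textbf{Periodic points in a dynamical ball.}
We shrink the ball to radius $e^{-\eta n}$ by Yomdin's method, and cut the orbit into boundedly many pieces. The equation $f^nx=x$ then becomes, up to a tiny error, a polynomial system in boundedly many variables, whose components we count. Polynomial approximation was applied to quantitatively nondegenerate periodic points by Yomdin \cite{Y85}. Counting clusters is in the spirit of the $\vep$-Nielsen classes of \cite{Brown} and the coarse B\'ezout theorem of \cite{Coarse}.

\item \textbf{Quiet times carry no entropy.}
Along an orbit we follow the ellipse of tangent vectors whose past iterates are small. While this ellipse is tiny, nearby orbits cannot separate. This is a version of the neutral blocks of Buzzi, Crovisier and Sarig \cite{BCSC}. They were adapted to saddles in \cite{LT2} by following the unstable direction. The ellipse has the advantage of being defined on every orbit.

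\item \textbf{Recovering the exponents.}
The ellipse obeys the Riccati recursion of Kalman filtering (see \cite{Bougerol}), which is a continuous map of a compact bundle. Its invariant measures show that a periodic orbit near a measure of maximal entropy, with few quiet times, has nearly the exponents of that measure.

\item \textbf{Almost sure nondegeneracy.}
In the Gevrey class the admissible range is so wide that a crude form of the interpolation method of Kaloshin and Hunt reaches it.
\end{enumerate}

\medskip
\noindent{\bf Organization of the paper}
\medskip

Section \ref{pre} collects the tools and reduces Theorems \ref{main} and \ref{anydim} to two propositions. These are proved in Sections \ref{sec:local} and \ref{sec:atypical}. Section \ref{sec:ae} proves Theorem \ref{ae} and Corollary \ref{zeta}, and Section \ref{sec:sharp} proves Theorem \ref{sharp}.

\section{Preliminaries}\label{pre}

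Unless stated otherwise, $f$ is a $C^\infty$ self-map of a closed manifold $M\subset\R^N$ of dimension $d$. All norms are induced by the Euclidean norm.

\subsection{Ergodic theory}

Let $\mathcal N_n(Y,\vep)$ be the least number of sets of $d_n$-diameter at most $\vep$ that cover $Y$. For a sequence $E=(E_n)$ of subsets of $M$, put
\[
\hh(E)=\sup_{\vep>0}\ \limsup_{n\to\infty}\frac1n\log\mathcal N_n(E_n,\vep).
\]
The value of $\hh$ on a finite union of sequences is the maximum of its values on them. If every $E_n$ is the same compact invariant set $X$, then $\hh(E)=\htop(f,X)$.

Let $\Mmax$ be the set of measures of maximal entropy (MMEs) of $f|_X$, ergodic or not. Entropy is upper semicontinuous on invariant measures \cite{Newhouse}, so $\Mmax$ is nonempty and compact. We use the Wasserstein distance $\dM$ on probability measures. It induces the weak$^*$ topology and has convex balls. For $x\in\Fix(f^n)$, let $\mu_x=\frac1n\sum_{k<n}\delta_{f^kx}$.

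If $f$ is a surface diffeomorphism, we write $\lambda^+(x)\gs\lambda^-(x)$ for the Lyapunov exponents. For a finite invariant measure $\nu$, put $\lambda^\pm(\nu)=\int\lambda^\pm\,d\nu$. Suppose that $h=\htop(f,X)>0$ and $\mu\in\Mmax$. Almost every ergodic component of $\mu$ has entropy $h$, so Ruelle's inequality \cite{Ruelle} for $f$ and $f^{-1}$ gives
\begin{equation}\label{ruelle}
\lambda^+(x)\gs h\quad\text{and}\quad\lambda^-(x)\ls-h
\qquad\text{for $\mu$-almost every }x.
\end{equation}

\subsection{Derivatives of iterates}

Using a cutoff function, extend $f$ to a compactly supported smooth map $F:\R^N\to\R^N$ that equals $f\circ\Pi$ near $M$. If $f$ is Gevrey, we take a Gevrey cutoff, so that $F$ is Gevrey. For $r\gs2$ put
\[
L=\max\{2,\|DF\|\},\qquad
R_r=\max\Bigl\{1,\ \max_{2\ls j\ls r}\bigl(\|D^jF\|/j!\bigr)^{1/(j-1)}\Bigr\}.
\]
If $f$ is Gevrey, $R_r$ grows at most polynomially in $r$. We have
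\begin{equation}\label{deriv}
\|D^jF^q\|\ls j!\,L^q(R_rL^q)^{j-1}\qquad(1\ls j\ls r,\ q\gs1).
\end{equation}
Indeed, the derivatives of $F$ of orders $1,\dots,r$ are bounded by those of $\varphi(t)=Lt/(1-R_rt)$ at $0$. By Fa\`a di Bruno's formula, those of $F^q$ are bounded by those of the iterate $\varphi^q(t)=L^qt/\bigl(1-R_r(1+L+\dots+L^{q-1})t\bigr)$.

\begin{lemma}\label{isolated}
There is $K_0>0$ with the following property. If $x\in\Fix(f^n)$ and $\Delta_n(x)\gs a$, where $0<a\ls1$, then $\{x\}$ is a $\tau$-cluster of $f^n$ for every $\tau\ls a^2e^{-K_0n}$.
\end{lemma}

\begin{proof}
Let $G=F^n-\mathrm{id}$. The map $D_xF^n$ has range in $T_xM$ and restricts to $D_xf^n$, so $|\det D_xG|=\Delta_n(x)$. Since $\|D_xG\|\ls2L^n$, the least singular value of $D_xG$ is at least $\sigma=a(2L^n)^{-N}$. By \eqref{deriv}, $\|D^2G\|\ls\Lambda=2R_2L^{2n}$. Hence
\[
|G(y)|\gs\tfrac12\sigma|y-x|\qquad\text{for }|y-x|\ls\sigma/\Lambda .
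\]
Thus $x$ is the only zero of $G$ in this ball, and $|G|\gs\sigma^2/(2\Lambda)$ on its boundary. For a suitable $K_0$ this exceeds $\tau$. The component of $x$ in $\{|G|\ls\tau\}$ then stays inside the ball.
\end{proof}

\subsection{Yomdin theory}\label{sec:yomdin}

Write $\|g\|_r=\max_{1\ls j\ls r}\|D^jg\|_\infty$. We use two classical results.

\begin{theorem}[Yomdin \cite{Y87}, Gromov {\cite[\S3]{Gromov}}]\label{YG}
There is $C_Y=C_Y(r,d,N)$ with the following property. Let $G:[0,1]^d\to\R^N$ be $C^r$ with $\|D^rG\|_\infty\ls A$, where $A\gs1$, and let $B$ be a closed ball of radius $1$. Then $G^{-1}(B)$ is covered by the images of at most $C_YA^{d/r}$ maps $\psi:[0,1]^d\to[0,1]^d$ of class $C^r$ with $\|\psi\|_r\ls1$ and $\|G\circ\psi\|_r\ls1$.
\end{theorem}

\begin{theorem}[Milnor {\cite[Theorem 3]{Milnor}}]\label{milnor}
A subset of $\R^k$ defined by non-strict polynomial inequalities whose degrees add up to $D$ has at most $(D+2)^k$ connected components.
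\end{theorem}

We iterate Theorem \ref{YG} in the usual way \cite{Y87,Buzzi97}, with an extra contraction at each step. Given $\eta>0$, choose integers $r\gs2$ and $p\gs1$, and then $\vep$, such that
\begin{equation}\label{param}
\frac{d\log L}{r-1}<\eta,\qquad
2^dC_Y\bigl((r!)^2L^p\bigr)^{d/r}\ls e^{\eta p},\qquad
\vep=\frac1{R_rL^p}.
\end{equation}
For a multiple $k$ of $p$, a \emph{chart of depth $k$} is a $C^r$ map $\phi:[0,1]^d\to M$ with
\begin{equation}\label{chart}
\|f^k\circ\phi\|_r\ls\vep,\qquad
\|D(f^j\circ\phi)\|_\infty\ls2^{(j-k)/p}\quad(0\ls j\ls k).
\end{equation}
Finitely many charts of depth $0$, say $C_0$ of them, cover $M$.

\begin{lemma}\label{refine}
Let $\phi$ be a chart of depth $k$, let $m$ be a multiple of $p$, and let $Y\subset M$ have $d_m$-diameter at most $\vep$. Then $\im\phi\cap f^{-k}Y$ is covered by at most $e^{\eta m}$ charts of depth $k+m$.
\end{lemma}

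\begin{proof}
By induction it suffices to treat $m=p$. By \eqref{deriv}, $\|D^jF^p\|\vep^j\ls r!L^p\vep$ for $1\ls j\ls r$. Fa\`a di Bruno's formula then gives $\|f^{k+p}\circ\phi\|_r\ls(r!)^2L^p\vep$. Apply Theorem \ref{YG} to $G=\vep^{-1}f^{k+p}\circ\phi$ and a unit ball containing $\vep^{-1}f^pY$. Precompose each resulting map with the $2^d$ homotheties of ratio $1/2$ that tile the cube. By \eqref{param}, we get at most $e^{\eta p}$ maps $\psi$, with $\|D\psi\|\ls1/2$ and $\|f^{k+p}\circ\phi\circ\psi\|_r\ls\vep$.

For $j\ls k$ we have $\|D(f^j\circ\phi\circ\psi)\|\ls2^{(j-k-p)/p}$. For $k<j\ls k+p$ this norm is at most $L^p\vep/2\ls1/2$, so the same bound holds. Hence each $\phi\circ\psi$ is a chart of depth $k+p$.
\end{proof}

The next lemma is a case of Yomdin's quantitative Sard theorem \cite{Y83}.

\begin{lemma}\label{sard}
There is $C_1=C_1(r,N)$ such that, if $g:[0,1]^2\to\R^N$ has $\|g\|_r\ls1$ and $0<s\ls1$, then $g(\{\|Dg\|\ls s\})$ is covered by at most $C_1s^{-2/(r-1)}$ sets of diameter at most $9s$.
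\end{lemma}

\begin{proof}
Apply Theorem \ref{YG}, with $r-1$ in place of $r$, to the map $G=Dg/(2s)$ with values in $\R^{2N}$ and to the unit ball at $0$. Keep the maps $\psi$ whose images meet $\{\|Dg\|\ls s\}$. For them $|G\circ\psi|\ls1+\sqrt2$, so $\|D(g\circ\psi)\|\ls6s$. Thus $\im(g\circ\psi)$ has diameter at most $9s$.
\end{proof}

\subsection{Hyperbolic periodic points}

The following is the only result we use from the recent preprints \cite{LT1,LT2}. It enters only in Theorem \ref{main} and, through it, in \eqref{full}.

\begin{theorem}[Liao and Tong {\cite[Theorems 1.1 and 1.4]{LT2}}]\label{LT}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface.
\begin{enumerate}
\item Let $\HH$ be a homoclinic class of entropy $h>0$, and let $0<\chi<h$. The number of $\chi$-hyperbolic saddles in $\HH$ of least period $n$ is $(l(\HH)+o(1))e^{nh}$ as $n\to\infty$ along multiples of $l(\HH)$.
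\item Let $0<\chi<h=\htop(f)$. For some $\delta_0>0$, the number of $\chi$-hyperbolic points in $\Fix(f^n)$, including sinks and sources, is $c_f(n)e^{nh}+O(e^{n(h-\delta_0)})$.
\end{enumerate}
\end{theorem}

Our counting results rest on two propositions.

\begin{proposition}\label{local}
For every $\eta>0$ there is $\vep>0$ with the following property. For every admissible sequence $(\tau_n)$ and all large $n$, each subset of $M$ of $d_n$-diameter at most $\vep$ meets at most $e^{\eta n}$ of the $\tau_n$-clusters of $f^n$.
\end{proposition}

\begin{proposition}\label{atypical}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface, let $X$ be a compact invariant set with $h=\htop(f,X)>0$, and let $\eta>0$. Call $x\in X\cap\Fix(f^n)$ \emph{$\eta$-typical} if some $\mu\in\Mmax$ satisfies
\[
\dM(\mu_x,\mu)<\eta,\qquad|\lambda^\pm(x)-\lambda^\pm(\mu)|<\eta .
\]
Let $E_n$ be the set of all other points of $X\cap\Fix(f^n)$. Then $\hh(E)<h$.
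\end{proposition}

Proposition \ref{atypical} extends \cite[Theorem 1.3]{LT2} from $\chi$-hyperbolic saddles to all periodic points.

\begin{proof}[Proof of Theorem \ref{anydim}]
The sequence $\tau_n=\gamma_n^2e^{-K_0n}$ is admissible. By Lemma \ref{isolated}, each point of $\Fix_\gamma(f,M,n)$ is a $\tau_n$-cluster. Proposition \ref{local} gives the first assertion. The second follows, since $\sharp\Fix_\gamma(f,M,n)\ls e^{\eta n}\mathcal N_n(M,\vep)$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be $\HH$ or $M$. In this proof $h=\htop(f,X)$ and $\chi=h/2$. Let $\mathcal S_n$ be the set of $\chi$-hyperbolic saddles in $X\cap\Fix(f^n)$, and let $E'_n=(X\cap\Fix(f^n))\setminus\mathcal S_n$. By \eqref{ruelle}, every $\chi$-typical point lies in $\mathcal S_n$. So Proposition \ref{atypical} gives $\delta>0$ with $\hh(E')<h-2\delta$. By Proposition \ref{local} with $\eta=\delta$, for every admissible $(\tau_n)$,
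\begin{equation}\label{fewclusters}
E'_n\text{ meets }O(e^{n(h-\delta)})\text{ of the $\tau_n$-clusters of }f^n .
\end{equation}
Taking $\tau_n=\gamma_n^2e^{-K_0n}/4$ and using Lemma \ref{isolated}, we obtain
\begin{equation}\label{fewpoints}
\sharp\{x\in E'_n:\Delta_n(x)\gs\gamma_n/2\}=O(e^{n(h-\delta)}).
\end{equation}
For large $n$ we have $\Delta_n\gs1$ on $\mathcal S_n$. Hence $\Fix_\gamma(f,X,n)$ consists of $\mathcal S_n$ and $O(e^{n(h-\delta)})$ other points. With Theorem \ref{LT}(1), this proves (1).

Now let $X=M$, and decrease $\delta$ so that $\delta\ls\min\{\delta_0,h/2\}$. For large $n$, the $\chi$-hyperbolic sinks and sources have $\Delta_n\gs1/2$, so they belong to the set in \eqref{fewpoints}. By Theorem \ref{LT}(2),
\[
\sharp\mathcal S_n=c_f(n)e^{nh}+O(e^{n(h-\delta)}).
\]
At most $\sum_{m\ls n/2}\sharp\mathcal S_m=O(e^{nh/2})$ points of $\mathcal S_n$ have least period less than $n$. This proves (2).

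If $\gamma_n\ls e^{-K_0n}$ and $n$ is large, each point of $\mathcal S_n$ is a $\gamma_n$-cluster by Lemma \ref{isolated}. Every other cluster meets $E_n'$, so (3) follows from \eqref{fewclusters}.
\end{proof}

\section{Counting orbits in a dynamical ball}\label{sec:local}

We begin with sets of exponentially small diameter.

\begin{lemma}\label{tiny}
Let $\eta>0$, and let $(\tau_n)$ be admissible. A set $Y\subset M$ of $d_n$-diameter at most $e^{-\eta n}$ meets at most $e^{o(n)}$ of the $\tau_n$-clusters of $f^n$, uniformly in $Y$.
\end{lemma}

\begin{proof}
Let $n$ be large, $\rho=e^{-\eta n}$ and $q=\lfloor\eta n/(3\log L)\rfloor$, so that $L^q\ls\rho^{-1/3}$. Choose times $0=k_0<\dots<k_m=n$ with gaps at most $q$ and $m=\lceil n/q\rceil$. The number $m$ is bounded independently of $n$. In this proof, let $r\gs2$ be the least integer such that
\[
\beta:=\rho^{r/3}\ls\frac{\tau_n}{4mL^n}.
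\]
If $\log(1/\tau_n)=O(n)$, then $r$ is bounded. Otherwise $f$ is Gevrey and $r\ls e^{o(n)}$. In both cases $r$ and $R_r$ are at most $e^{o(n)}$, so $R_r\ls\rho^{-1/3}$ for large $n$.

Fix $z\in Y$ and put $z_i=f^{k_i}z$. Let $T_i$ be the Taylor polynomial of degree $r-1$ of $F^{k_{i+1}-k_i}$ at $z_i$. By \eqref{deriv},
\begin{equation}\label{taylor}
|F^{k_{i+1}-k_i}(y)-T_i(y)|\ls(R_rL^q\rho)^r\ls\beta
\qquad\text{for }|y-z_i|\ls\rho .
\end{equation}
With the convention $y_m=y_0$, define
\[
Z=\bigl\{(y_0,\dots,y_{m-1})\in\R^{Nm}:\ |y_i-z_i|^2\ls\rho^2,\ \ |T_i(y_i)-y_{i+1}|^2\ls\beta^2\ \ (0\ls i<m)\bigr\}.
\]
By Theorem \ref{milnor}, $Z$ has at most $(4mr+2)^{Nm}=e^{o(n)}$ components. By \eqref{taylor}, it contains $(f^{k_i}x)_{i<m}$ for every $x\in Y\cap\Fix(f^n)$.

Conversely, let $(y_i)\in Z$. Then $|F^{k_{i+1}-k_i}(y_i)-y_{i+1}|\ls2\beta$ for each $i$, and so
\[
|F^n(y_0)-y_0|\ls2m\beta L^n\ls\tau_n/2 .
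\]
Since $y_0$ is close to $M$, we have $F^n(y_0)=f^n(\Pi y_0)\in M$. Therefore $|y_0-\Pi y_0|\ls\tau_n/2$ and $|f^n(\Pi y_0)-\Pi y_0|\ls\tau_n$. The continuous map $(y_i)\mapsto\Pi y_0$ thus sends each component of $Z$ into one component of $\{x\in M:|f^nx-x|\ls\tau_n\}$. Its image contains $Y\cap\Fix(f^n)$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Take $r,p,\vep$ as in \eqref{param}. Let $Y$ have $d_n$-diameter at most $\vep$. By Lemma \ref{refine}, it is covered by at most $C_0e^{\eta n}$ charts $\phi$ of depth $p\lfloor n/p\rfloor$. By \eqref{chart} and $L^p\vep\ls1$, they satisfy $\|D(f^j\circ\phi)\|\ls1$ for all $j\ls n$. Cutting the cube into small cubes, we cover each $\im\phi$ by $O(e^{d\eta n})$ sets of $d_n$-diameter at most $e^{-\eta n}$. By Lemma \ref{tiny}, $Y$ meets at most $e^{(d+2)\eta n}$ clusters for large $n$. Since $\eta$ is arbitrary and $\vep$ does not depend on $(\tau_n)$, the proposition follows.
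\end{proof}

\section{Counting atypical orbits}\label{sec:atypical}

Throughout this section, $f$, $X$ and $h$ are as in Proposition \ref{atypical}.

\subsection{Orbits far from the MMEs}

The first step is standard; compare \cite[\S3]{LT1}.

\begin{lemma}\label{far}
For $\eta>0$, the sets $V_n=\{x\in X\cap\Fix(f^n):\dM(\mu_x,\Mmax)\gs\eta\}$ satisfy $\hh(V)<h$.
\end{lemma}

\begin{proof}
The invariant probability measures on $X$ at distance at least $\eta$ from $\Mmax$ form a compact set. Cover it by finitely many closed balls $\mathcal B$, in the space of invariant probability measures on $X$, that are disjoint from $\Mmax$. By upper semicontinuity, the supremum $h_{\mathcal B}$ of the entropy on $\mathcal B$ is less than $h$.

Let $Y_n\subset\{x\in V_n:\mu_x\in\mathcal B\}$ be $\vep$-separated for $d_n$. By Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Walters}, some limit point of the measures $\frac1{\sharp Y_n}\sum_{x\in Y_n}\mu_x$ has entropy at least $\limsup\frac1n\log\sharp Y_n$. It lies in $\mathcal B$ by convexity. Hence $\hh(V)\ls\max_{\mathcal B}h_{\mathcal B}<h$.
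\end{proof}

\subsection{Orbits with many quiet times}

For $x\in M$ and $k\gs0$, put
\[
A_k=D_xf^k,\qquad Q_k=\sum_{j=0}^kA_j^*A_j,\qquad S_k(x)=A_kQ_k^{-1}A_k^* .
\]
The operator $S_k(x)$ describes the image under $A_k$ of the ellipse $\{w:\sum_{j\ls k}|A_jw|^2\ls1\}$. Since $\|S_k(x)\|=\|A_kQ_k^{-1/2}\|^2$, we have
\begin{equation}\label{ellipse}
|A_kw|^2\ls\|S_k(x)\|\sum_{j=0}^k|A_jw|^2\qquad(w\in T_xM).
\end{equation}
Let $\widehat M$ be the compact space of pairs $(x,S)$, where $S$ is a symmetric operator on $T_xM$ with $0\ls S\ls I$. Define a continuous map $\widehat f$ of $\widehat M$ by
\[
\widehat f(x,S)=\bigl(fx,\ T(I+T)^{-1}\bigr),\qquad T=T(x,S)=D_xf\,S\,(D_xf)^* .
\]
The definition of $S_k$ gives $S_{k+1}^{-1}=I+T(f^kx,S_k)^{-1}$. Hence
\begin{equation}\label{riccati}
(f^kx,S_k(x))=\widehat f^{\,k}(x,I),\qquad\|S_{k+1}(x)\|\ls L^2\|S_k(x)\| .
\end{equation}
For $\alpha\in(0,1)$ and $\sigma>0$, define
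\[
W_n(\alpha,\sigma)=\bigl\{x\in X:\ \sharp\{0\ls k<n:\|S_k(x)\|\ls\sigma\}\gs\alpha n\bigr\}.
\]

\begin{lemma}\label{quiet}
For every $\alpha\in(0,1)$ there is $\sigma>0$ such that $\hh(W(\alpha,\sigma))\ls(1-\alpha/2)h$.
\end{lemma}

\begin{proof}
Let $\eta=\alpha h/6$, and take $r,p,\vep$ as in \eqref{param}. Choose a multiple $q$ of $p$ so large that, with $s=\vep L^{-q}/9$,
\[
2\ls e^{\eta q},\qquad
\mathcal N_q(X,\vep)\ls e^{(h+\eta)q},\qquad
C_1s^{-2/(r-1)}\ls e^{\eta q}.
\]
The last condition can be met by the first inequality in \eqref{param}. Put $\sigma=L^{-2q}s^2/(2p)$ and $b=\lfloor n/q\rfloor$.

Call an index $0\ls i<b$ \emph{quiet} for $x$ if $\|S_{iq}(x)\|\ls s^2/(2p)$. If $\|S_k(x)\|\ls\sigma$ and $k\ls(b-1)q$, then $\lceil k/q\rceil$ is quiet, by \eqref{riccati}. So every point of $W_n(\alpha,\sigma)$ has at least $\alpha b-2$ quiet indices.

Fix $J\subset\{0,\dots,b-1\}$, and let $W_J$ be the set of $x\in X$ for which all indices in $J$ are quiet. We cover $W_J$ by charts of depths $0,q,\dots,bq$ in turn. Let $\phi$ be a chart of depth $k=iq$, and put $Y=f^k(W_J\cap\im\phi)$. Since $Y\subset X$, we always have $\mathcal N_q(Y,\vep)\ls e^{(h+\eta)q}$.

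If $i\in J$ and $\phi(t)\in W_J$, then \eqref{ellipse} and \eqref{chart} give
\[
\|D_t(f^k\circ\phi)\|^2\ls\frac{s^2}{2p}\sum_{j\gs0}4^{-j/p}\ls s^2 .
\]
By Lemma \ref{sard}, $Y$ is then covered by at most $e^{\eta q}$ sets of diameter at most $\vep L^{-q}$. Thus $\mathcal N_q(Y,\vep)\ls e^{\eta q}$ when $i\in J$.

By Lemma \ref{refine}, $W_J\cap\im\phi$ is covered by at most $e^{\eta q}\mathcal N_q(Y,\vep)$ charts of depth $k+q$. After $b$ steps, $W_J$ is covered by at most $C_0e^{2\eta n}e^{hq(b-\sharp J)}$ charts of depth $bq$. There are at most $2^b\ls e^{\eta n}$ sets $J$. Hence $W_n(\alpha,\sigma)$ is covered by at most
\[
C_0\,e^{2hq}\,e^{((1-\alpha)h+3\eta)n}
\]
charts of depth $bq$. Each of them satisfies $\|D(f^j\circ\phi)\|\ls L^q$ for $j\ls n$. So for every $\vep'>0$, the number $\mathcal N_n(\im\phi,\vep')$ is bounded independently of $n$ and $\phi$. This proves the lemma.
\end{proof}

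\subsection{Convergence of Lyapunov exponents}

Consider a sequence of points $x=x_j\in X\cap\Fix(f^n)$, with $n=n_j\to\infty$. We omit the index $j$. Call the sequence \emph{active} if for every $\alpha\in(0,1)$ there is $\sigma>0$ such that $x\notin W_n(\alpha,\sigma)$ for all large $j$.

We will use the following fact. If $0\ls a\ls b\ls n$ depend on $j$ and $\frac1n\sum_{a\ls k<b}\delta_{f^kx}\to\nu$, then $\nu$ is invariant and
\begin{equation}\label{usc}
\begin{aligned}
\log\|D_{f^ax}f^{b-a}\|&\ls n\lambda^+(\nu)+o(n),\\
\log|\det D_{f^ax}f^{b-a}|&=n\lambda^+(\nu)+n\lambda^-(\nu)+o(n).
\end{aligned}
\end{equation}
The second line holds because $\log|\det Df|$ is continuous. For the first, subadditivity bounds the left side by $\sum_{a\ls k<b}\frac1m\log\|D_{f^kx}f^m\|+O(m)$ for each $m$, and $\frac1m\int\log\|Df^m\|\,d\nu\to\lambda^+(\nu)$.

\begin{lemma}\label{norm}
If the sequence is active and $\mu_x\to\mu\in\Mmax$, then $\frac1n\log\|D_xf^n\|\to\lambda^+(\mu)$.
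\end{lemma}

\begin{proof}
The upper bound is \eqref{usc}. For the lower bound we may pass to subsequences freely.

\smallskip
\noindent{\bf Step 1:} $\frac12\log\det Q_n\gs n\lambda^+(\mu)-o(n)$.

Consider the continuous function $u(y,S)=\frac12\log\det(I+T(y,S))$ on $\widehat M$. Write $\widehat f^{\,m}(y,S)=(f^my,S^{(m)})$, and form $A_m$ and $Q_m$ at $y$. We claim that
\begin{equation}\label{telescope}
\sum_{k<m}u\bigl(\widehat f^{\,k}(y,S)\bigr)=\tfrac12\log\det\bigl(I+S^{1/2}(Q_m-I)S^{1/2}\bigr).
\end{equation}
By continuity we may assume that $S$ is invertible. Induction gives $A_m^*(S^{(m)})^{-1}A_m=S^{-1}+Q_m-I$. Also $\det(I+T)=\det T/\det(T(I+T)^{-1})$, so the sum telescopes to $\frac12\log\bigl(|\det A_m|^2\det S/\det S^{(m)}\bigr)$. This proves \eqref{telescope}. Since $Q_m-I\gs A_m^*A_m$ for $m\gs1$, and $T(I+T)^{-1}\ls T$, we get
\begin{equation}\label{twobounds}
\sum_{k<m}u\bigl(\widehat f^{\,k}(y,S)\bigr)\gs\log\|A_mS^{1/2}\|,
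\qquad
\|S^{(m)}\|\ls\|A_mS^{1/2}\|^2 .
\end{equation}

Let $\widehat\mu$ be a limit of $\frac1n\sum_{k<n}\delta_{\widehat f^{\,k}(x,I)}$. It is invariant and projects to $\mu$. Since the sequence is active, for every $\alpha$ there is $\sigma$ with $\widehat\mu\{\|S\|<\sigma\}\ls\alpha$. So $\widehat\mu$-almost every $(y,S)$ has $S\ne0$. Almost every $(y,S)$ is also recurrent, and then $\|A_mS^{1/2}\|$ does not tend to $0$, by \eqref{twobounds}. In view of \eqref{ruelle}, the range of $S$ is not contained in the stable Oseledets line at $y$. Hence $\frac1m\log\|A_mS^{1/2}\|\to\lambda^+(y)$.

Birkhoff's theorem and \eqref{twobounds} now give $\int u\,d\widehat\mu\gs\lambda^+(\mu)$. On the other hand, \eqref{telescope} at $(x,I)$ shows that $\frac1{2n}\log\det Q_n\to\int u\,d\widehat\mu$. This completes Step 1.

\smallskip
\noindent{\bf Step 2:} $\log\|A_n\|\gs n\lambda^+(\mu)-o(n)$.

In orthonormal bases, the Cauchy--Binet formula writes $\det Q_n$ as the sum of the squared determinants of all pairs of rows taken from $A_0,\dots,A_n$. Let $a\ls b$. Since $A_b=D_{f^ax}f^{b-a}A_a$, a row of $A_a$ and a row of $A_b$ have determinant at most $|\det A_a|\,\|D_{f^ax}f^{b-a}\|$ in absolute value. By Step 1, there are $0\ls a\ls b\ls n$ with
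\begin{equation}\label{ab}
n\lambda^+(\mu)-o(n)\ls\log|\det A_a|+\log\|D_{f^ax}f^{b-a}\| .
\end{equation}
We may assume that the measures $\frac1n\sum\delta_{f^kx}$, summed over $[0,a)$, $[a,b)$ and $[b,n)$, converge to $\nu_1,\nu_2,\nu_3$. Their sum is $\mu$. By \eqref{ab}, \eqref{usc} and \eqref{ruelle},
\[
\lambda^+(\mu)\ls\lambda^+(\nu_1)+\lambda^-(\nu_1)+\lambda^+(\nu_2)
\ls\lambda^+(\mu)-h\,\nu_1(M)-h\,\nu_3(M).
\]
Thus $a=o(n)$ and $n-b=o(n)$. Since $Df$ and $Df^{-1}$ are bounded, the right side of \eqref{ab} equals $\log\|A_n\|+o(n)$.
\end{proof}

A matrix of large norm may still have small eigenvalues. We exclude this by using a second starting point on the orbit, as in the avalanche principle \cite{GS}. Put $x'=f^{\lfloor n/2\rfloor}x$.

\begin{lemma}\label{eigen}
If the sequences $x$ and $x'$ are both active and $\mu_x\to\mu\in\Mmax$, then $\lambda^\pm(x)\to\lambda^\pm(\mu)$.
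\end{lemma}

\begin{proof}
Let $k=\lfloor n/2\rfloor$, $U=D_xf^k$ and $V=D_{x'}f^{n-k}$. By Lemma \ref{norm}, both $\|VU\|$ and $\|UV\|$ equal $e^{n\lambda^+(\mu)+o(n)}$. We may assume that the measures $\frac1n\sum\delta_{f^ix}$, summed over $[0,k)$ and $[k,n)$, converge to $\nu$ and $\nu'$. Each has mass $1/2$, and $\nu+\nu'=\mu$. Since $\|VU\|\ls\|V\|\|U\|$, the upper bounds \eqref{usc} are attained:
\[
\|U\|=e^{n\lambda^+(\nu)+o(n)},\qquad\|V\|=e^{n\lambda^+(\nu')+o(n)} .
\]
By \eqref{usc} and \eqref{ruelle}, the ratio $|\det U|/\|U\|^2$ of the singular values of $U$ is at most $e^{-nh+o(n)}$. The same holds for $V$. So there are maps $U_0,V_0$ of rank one and norm one with
\[
U/\|U\|=U_0+O(e^{-nh/2}),\qquad V/\|V\|=V_0+O(e^{-nh/2}).
\]
It follows that $\|V_0U_0\|$ and $\|U_0V_0\|$ are at least $e^{-o(n)}$. Maps of rank one and norm one satisfy $|\tr(V_0U_0)|=\|V_0U_0\|\,\|U_0V_0\|$. Hence $|\tr(VU)|=e^{n\lambda^+(\mu)+o(n)}$.

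The spectral radius of $VU=D_xf^n$ lies between $|\tr(VU)|/2$ and $\|VU\|$, so $\lambda^+(x)\to\lambda^+(\mu)$. The second line of \eqref{usc} then gives $\lambda^-(x)\to\lambda^-(\mu)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{atypical}]
For $i\gs2$, let $\sigma_i$ be given by Lemma \ref{quiet} with $\alpha=1/i$. For $j\gs2$, let $E^j_n$ be the set of $x\in X\cap\Fix(f^n)$ such that
\[
\dM(\mu_x,\Mmax)\gs1/j
\qquad\text{or}\qquad
\{x,x'\}\cap\bigcup_{2\ls i\ls j}W_n(1/i,\sigma_i)\ne\emptyset .
\]
The map $f$ is a $d_n$-isometry of $\Fix(f^n)$. So Lemmas \ref{far} and \ref{quiet} give $\hh(E^j)<h$ for each $j$.

It remains to find $j$ such that $E_n\subset E_n^j$ for all $n\gs j$. If there is none, choose $n_j\gs j$ and $x_j\in E_{n_j}\setminus E^j_{n_j}$ for every $j$. The sequences $x_j$ and $x_j'$ are active. Along a subsequence, $\mu_{x_j}$ converges to some $\mu\in\Mmax$. By Lemma \ref{eigen}, $x_j$ is $\eta$-typical for large $j$ in this subsequence. This contradicts $x_j\in E_{n_j}$.
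\end{proof}

\section{Periodic orbits of almost every diffeomorphism}\label{sec:ae}

Fix a $C^\infty$ diffeomorphism $f$ of a closed analytic manifold of dimension $d$, and a small $\theta$ in \eqref{family}. In this section $C$ denotes constants that depend only on $M$, $f$ and $\theta$, and may change from line to line.

\begin{proposition}\label{nondeg}
For almost every $\xi$ and all large $n$, every $x\in\Fix(f_\xi^n)$ satisfies
\[
|\det(I-D_xf_\xi^n)|\gs\exp\bigl(-e^{C(\log n)^2}\bigr).
\]
\end{proposition}

Kaloshin and Hunt \cite{KH01,KH07} give the much stronger bound $\exp(-Cn^{1+\vep})$ in their setting. The weaker bound is enough here, and their ideas of discretization and interpolation yield a short proof of it.

\subsection{Separated orbits}

\begin{lemma}\label{anti}
Let $J:[-1,1]^D\to\R^m$ be $C^2$ with $\|J\|_2\ls\Lambda$, where $\Lambda\gs\max\{2,D\}$. Let $\Omega$ be the set where $DJ$ has a right inverse of norm at most $\Lambda$. For every Borel set $Z\subset\R^m$, the normalized volume of $\Omega\cap J^{-1}Z$ is at most $\Lambda^{c}\Leb(Z)$, where $c$ depends only on $m$.
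\end{lemma}

\begin{proof}
By the Cauchy--Binet formula, at each point of $\Omega$ some $m\times m$ minor of $DJ$ is at least $\Lambda^{-2m}$ in absolute value. There are at most $\Lambda^m$ minors. Fix one, and freeze the other $D-m$ coordinates. Where this minor is that large, the derivative in the $m$ free coordinates has least singular value at least $\Lambda^{1-3m}$.

Cut $[-1,1]^m$ into cubes of diameter at most $\Lambda^{-3m-1}$. Their number is bounded by a power of $\Lambda$ depending only on $m$. On a cube that contains a point as above, $|J(v)-J(w)|\gs\Lambda^{-3m}|v-w|$. So $J^{-1}Z$ has volume at most $\Lambda^{3m^2}\Leb(Z)$ in that cube. Sum over the cubes and the minors, and apply Fubini's theorem.
\end{proof}

For $x\in M$, let $\Pi_x$ be the orthogonal projection onto $T_xM$. Regard $G_q(x)=D_xf_\xi^q\circ\Pi_x$ as an $N\times N$ matrix. Its norm, and its Lipschitz constant in $x$, are at most $C^q$.

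\begin{lemma}\label{separated}
There is $C_2$ with the following property. Let $q\mid n$ and $0<\rho,\vep\ls1/2$. Let $\mathcal E(n,q,\rho,\vep)$ be the event that some $x\in M$ satisfies
\begin{enumerate}
\item[(i)] $|f_\xi^qx-x|\ls\vep$;
\item[(ii)] $|f_\xi^ix-f_\xi^jx|\gs\rho$ for $0\ls i<j<q$;
\item[(iii)] $|\det(I-G_q(x)^{n/q})|\ls\vep$.
\end{enumerate}
Then $\mathcal E(n,q,\rho,\vep)$ has probability at most $\rho^{-C_2n}\vep^{1/d}$.
\end{lemma}

\begin{proof}
We may assume that $\vep\ls\rho^{C'n}$ for a large constant $C'$, since otherwise the bound is trivial once $C_2\gs C'$. Take an $\vep$-dense subset of $M$ with at most $C\vep^{-d}$ points. On the event, one of its points satisfies (i) and (iii) with $\vep'=C^n\vep$ in place of $\vep$, and (ii) with $\rho/2$ in place of $\rho$. Fix a point $x$ of this subset. It suffices to show that these modified conditions hold at $x$ with probability at most $\rho^{-Cn}\vep^{d+1/d}$.

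Freeze the coefficients $\xi_\alpha$ with $|\alpha|\gs2q$. The others range over a cube of dimension $D\ls N(2q)^N$. On this cube define
\[
J(\xi)=\bigl(\Pi_x(f_\xi^qx-x),\ \Pi_x\circ D_xf_\xi^q\bigr)\in T_xM\times\operatorname{End}(T_xM).
\]
By the chain rule, $\|J\|_2\ls C^n$.

We claim that $DJ$ has a right inverse of norm at most $\rho^{-Cn}$ wherever the modified conditions hold. Write $x_i=f_\xi^ix$. For a vector $a\in\R^N$ and an $N\times N$ matrix $B$, consider the polynomial map
\[
\zeta(y)=\bigl(a+B(y-x_{q-1})\bigr)\prod_{i<q-1}|y-x_i|^2 .
\]
It has degree less than $2q$, and its $1$-jet vanishes at $x_0,\dots,x_{q-2}$. The product is at least $(\rho/2)^{2q}$ at $x_{q-1}$. So any $1$-jet of norm one at $x_{q-1}$ is realized by some $\zeta$ whose coordinates in the expansion \eqref{family} have norm at most $\rho^{-Cn}$.

Varying $\xi$ in the direction $\zeta$ changes neither $x_{q-1}$ nor $D_xf_\xi^{q-1}$. Since $\Pi$ is a submersion, these variations move the $1$-jet of $f_\xi$ at $x_{q-1}$ in any prescribed direction, with a uniformly bounded loss. The inverse of $D_xf_\xi^{q-1}$ has norm at most $C^n$. By (i), the inverse of $\Pi_x:T_{x_q}M\to T_xM$ has norm at most $2$. The claim follows.

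Let $k=n/q$ and $J(\xi)=(v,H)$. Then $\det(I-G_q(x)^k)=\det(I-H^k)$. So the modified conditions put $J(\xi)$ in
\[
Z=\bigl\{(v,H):\ |v|\ls\vep',\ \|H\|\ls C^n,\ |\det(I-H^k)|\ls\vep'\bigr\}.
\]
Each such $H$ has an eigenvalue $\lambda$ with $\bigl||\lambda|-1\bigr|\ls|\lambda^k-1|\ls(\vep')^{1/d}$. On each ray from the origin of $\operatorname{End}(T_xM)$, this confines $H$ to at most $d$ intervals of length at most $C^n(\vep')^{1/d}$. Polar coordinates give $\Leb(Z)\ls C^n\vep^{d+1/d}$. Lemma \ref{anti}, with $\Lambda=\rho^{-Cn}$ and $m=d+d^2$, finishes the proof.
\end{proof}

\subsection{Arbitrary orbits}

\begin{proof}[Proof of Proposition \ref{nondeg}]
Let $B$ be a large constant and $\ell=\lfloor\log_2n\rfloor+1$. Put
\[
\vep_j=\exp\bigl(-(Bn)^{\ell+1-j}\bigr)\qquad(0\ls j\ls\ell).
\]
Then $\vep_j=\vep_{j+1}^{Bn}$ and $\vep_j\ls e^{-Bn}$. Suppose that $x\in\Fix(f_\xi^n)$ has $|\det(I-D_xf_\xi^n)|\ls\vep_0$. Write $x_i=f_\xi^ix$, and for $k\in\Z/n\Z$ put
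\[
\omega(k)=\max_i|x_{i+k}-x_i| .
\]
This function is subadditive. By periodicity, $\omega(k)\ls C^n\min_i|x_{i+k}-x_i|$.

Take the largest $j\ls\ell$ for which some divisor $q$ of $n$ satisfies $q\ls2^{-j}n$ and $\omega(q)\ls\vep_j$. The choice $j=0$, $q=n$ qualifies, and $j<\ell$ because $2^{-\ell}n<1$.

We claim that $x_0,\dots,x_{q-1}$ are $\vep_{j+1}^2$-separated. Otherwise $\omega(k)\ls C^n\vep_{j+1}^2$ for some $0<k<q$. The divisor $q'=\gcd(k,q)$ is at most $q/2$, and $q'\equiv ak+bq\pmod n$ with $0\ls a,b<n$. For large $B$ this gives
\[
\omega(q')\ls n\,\omega(k)+n\,\omega(q)\ls\vep_{j+1},
\]
which contradicts the maximality of $j$.

The matrix $G_n(x)$ is the product of the matrices $G_q(x_{iq})$ for $0\ls i<n/q$, and $|x_{iq}-x|\ls n\vep_j$. Also $\det(I-G_n(x))=\det(I-D_xf_\xi^n)$. Hence
\[
|\det(I-G_q(x)^{n/q})|\ls\vep_0+C^n\vep_j\ls\vep_j^{1/2}.
\]
So the event $\mathcal E(n,q,\vep_{j+1}^2,\vep_j^{1/2})$ occurs. By Lemma \ref{separated}, for large $B$ its probability is at most
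\[
\vep_{j+1}^{\,Bn/(2d)-2C_2n}\ls e^{-n}.
\]
There are at most $n\ell$ pairs $(q,j)$, and $\sum_nn\ell e^{-n}<\infty$. By the Borel--Cantelli lemma, almost surely no such $x$ exists for large $n$. Finally, $\log(1/\vep_0)=(Bn)^{\ell+1}\ls e^{C(\log n)^2}$ for $n\gs2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ae}]
The map $g=f_\xi$ is Gevrey, so $\gamma_n=\exp(-e^{C(\log n)^2})$ is admissible for it. By Proposition \ref{nondeg}, almost surely $\Fix(g^n)=\Fix_\gamma(g,M,n)$ for all large $n$. Apply Theorems \ref{anydim} and \ref{main}(2). The sets $\Fix(g^n)$ are finite for small $n$ as well, because $\Fix(g^n)\subset\Fix(g^{kn})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zeta}]
Embed the surface analytically in $\R^N$. Polynomial approximation followed by $\Pi$ shows that analytic diffeomorphisms are $C^\infty$-dense. Positive entropy is an open condition \cite{Katok}. So density follows from Theorem \ref{ae} by letting $\theta\to0$. If \eqref{full} holds, the zeta function equals $e^{u(z)}\prod_i\bigl(1-(e^hz)^{l_i}\bigr)^{-1}$, where $u$ is holomorphic for $|z|<e^{-h+\delta}$.
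\end{proof}

\section{Periodic orbits beyond the admissible range}\label{sec:sharp}

As in \cite{Kaloshin,Asaoka}, we create many periodic points by perturbing curves of periodic points. Here we also keep track of their degeneracy.

\begin{proof}[Proof of Theorem \ref{sharp}]
In the first case, let $c=1$ and choose an infinite set $\mathcal I$ of integers along which $\frac1n\log(1/\gamma_n)\to\infty$. In the second case, choose $c>0$ and an infinite set $\mathcal I$ on which $\log(1/\gamma_n)\gs e^{2cn}$. Put
\[
m_n=n\lceil e^{cn}\rceil,\qquad
w_n(u)=\frac1n+\frac{\gamma_n}{m_n}\sin(2\pi m_nu)\qquad(u\in\R/\Z).
\]
In the first case, $w_n\to0$ in $C^\infty$ along $\mathcal I$. In the second, $w_n\to0$ along $\mathcal I$ in the Gevrey norm $\|w\|_G=\sup_{j\gs0}\|D^jw\|_\infty/(j!)^2$, because $\|w_n\|_G\ls1/n+\gamma_ne^{2\pi m_n}$. This norm is complete and satisfies $\|vw\|_G\ls3\|v\|_G\|w\|_G$. It is finite on bump functions of Gevrey order $3/2$.

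Embed the annulus $\R/\Z\times(0,1)$ in a chart of $M$ by polar coordinates. Choose disjoint closed intervals $I_0,I_1,\ldots\subset[1/4,3/4]$ with midpoints $t_k$. Let $\beta_k$ be a bump function of Gevrey order $3/2$, supported in $I_k$ and equal to $1$ near $t_k$. For $k\gs1$ put
\[
v_k(u,t)=\beta_k(t)\Bigl(w_{n_k}(u),\ -\frac{t-t_k}{n_k}\Bigr).
\]
If the $n_k\in\mathcal I$ increase fast enough, then $\sum_kv_k$ converges in $C^\infty$, or in $\|\cdot\|_G$ in the second case, and its derivative has norm less than $1/2$. So $f_1=\mathrm{id}+\sum_kv_k$ extends by the identity to a diffeomorphism of $M$ of the required class. On the annulus it is a skew product of circle diffeomorphisms over an interval homeomorphism. Hence it has zero entropy \cite{Bowen71}.

Let $n=n_k$. Since $n\mid m_n$, the $m_n$ points $(i/m_n,t_k)$ have least period $n$. At each of them, $Df_1$ is diagonal with entries $1+2\pi\gamma_n$ and $1-1/n$. Therefore
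\[
\Delta_n=\bigl((1+2\pi\gamma_n)^n-1\bigr)\bigl(1-(1-1/n)^n\bigr)\gs2\pi(1-e^{-1})\gamma_n\gs\gamma_n .
\]

It remains to add a little entropy. Take a compactly supported Gevrey diffeomorphism $g$ of the plane with a horseshoe; one is obtained by mollifying a smooth example. Choose an integer $b>\htop(g)/c$. Place a rescaled copy of $g$ in a disc of diameter less than $1/b$ inside $\{\beta_0=1\}$. Let $f_0$ be this copy followed by the twist $(u,t)\mapsto(u+\beta_0(t)/b,t)$. The map $f_0$ permutes $b$ disjoint discs cyclically, with return map conjugate to $g$, and it equals the twist elsewhere. So $\htop(f_0)=\htop(g)/b$.

The diffeomorphism $f=f_0\circ f_1$ equals $f_0$ on the invariant annulus $\R/\Z\times I_0$, and equals $f_1$ outside it. Thus $0<\htop(f)<c$, while $\sharp P_\gamma(f,M,n_k)\gs e^{cn_k}$ for all $k\gs1$.
\end{proof}

\end{document}
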